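# Constant Q-curvature and conformal Hodge theory: generic solvability, and counterexamples on every manifold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $M$ is a closed connected manifold of even dimension $n=2N\ge4$. Metrics are Riemannian and carry the $C^\infty$ topology, and $\Delta\geq 0$. The source paper of Branson and Gover is cited as [BG].

The critical GJMS operator $P_g=\Delta^N+\cdots$ and Branson's Q-curvature satisfy
$$Q_{\hat g}\,dv_{\hat g}=(Q_g+P_gw)\,dv_g,\qquad \hat g=e^{2w}g .$$
Hence $\int uQ\,dv$ is conformally invariant for every $u\in\ker P$. Put $\kappa(g)=\int Q_g\,dv_g$, and let $\Lambda_n=(n-1)!\,|S^n|$ be its value on the round sphere. This paper addresses two questions.

**Does every conformal class contain a metric of constant Q-curvature?** Following work of Chang–Yang and Brendle, the best general result is the following.

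> **Theorem** (Djadli–Malchiodi [DM] for $n=4$, Ndiaye [N] in general). If $\ker P_g=\mathbb R$ and $\kappa(g)\notin\{\Lambda_n,2\Lambda_n,\dots\}$, then $[g]$ contains a metric of constant Q-curvature.

Li–Li–Liu and Ndiaye treated excluded values of $\kappa$ under further hypotheses. Gover [G] observed that the invariants $\int uQ$ could obstruct existence. I know of no earlier example of nonexistence, and of no proof that the kernel hypothesis is generic.

**Does conformal Hodge theory compute de Rham cohomology?** [BG] constructs operators $L_k,G_k$ on $k$-forms, with $L_0$ a multiple of $P$, and the conformal harmonic spaces $\mathcal H^k=\ker d\cap\ker G_k$. It proves that $\mathcal H^{k+1}\cong H^{k+1}(M)$ under *strong $k$-regularity*, meaning $\ker L_k=\ker d$, and it predicts that regularity is generic.

The known results concern special geometries. They include Einstein metrics (Eastwood–Singer, Gover–Šilhan) and, for $k=0$, four-manifolds with positive Yamabe constant and $\kappa\ge0$ (Gursky). Generic invertibility is known for the second-order conformal Laplacian (Gover–Hassannezhad–Jakobson–Levitin).

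The new results are as follows.

**Theorem A.** *Every $M$ carries a conformal class in which the Q-curvature of every metric takes both positive and negative values. In particular, this class contains no metric of constant Q-curvature.*

**Theorem B.** *The following hold on every $M$.*

1. *For an open dense set of metrics, $\ker L_k=\ker d$ for all $0\le k\le N-1$. For these metrics $\ker P=\mathbb R$, and every de Rham class of degree at most $N$ has a unique conformally harmonic representative.*
2. *For each $k\le N-2$, the set of metrics with $\ker L_k=\ker d$ has infinitely many components.*
3. *For each nonzero class in $H^1(M)$, there is a metric for which that class has no conformally harmonic representative.*

**Theorem C.** *On every $M$, an open dense set of conformal classes contain a metric of constant Q-curvature.*

Theorem B(1) proves the Branson–Gover prediction in its strong form. Theorem A shows that the kernel hypothesis of [DM, N] cannot be removed on any manifold.

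The main tool is the *second* variation of a null form under a rapidly oscillating change of metric. Its limit is an explicit pointwise expression, so genericity needs neither a formula for $L_k$ nor unique continuation. Oscillating correctors are borrowed from homogenisation theory. Lemma 5.1 adapts the second-order open mapping idea of Agrachev–Sarychev. Attributions and statements of priority are from memory.

## 2. The energy form

A prime denotes $\partial_s$, and $[s^j]$ extracts a Taylor coefficient. We use two published facts.

**(F1)** [FG, Chapter 3, with $\rho=2s$.] There is a family $g_s=g+O(s)$, unique modulo $s^N$, such that $A=g_s^{-1}g_s'$ satisfies
$$sA'+\tfrac12s(\operatorname{tr}A)A-(N-1)A-\tfrac12(\operatorname{tr}A)I+2g_s^{-1}\operatorname{Ric}(g_s)=O(s^{N-1}).\tag{1}$$
For $j<N$, the coefficient $[s^j]g_s$ is determined recursively and is a natural tensor with $2j$ derivatives of $g$. The trace-free part of the $s^{N-1}$ coefficient in (1) is a nonzero constant times the obstruction tensor $\mathcal O_g$. It is unaffected by $O(s^N)$ terms in $g_s$. The ambient metric has the form $4s\,dt^2+4t\,dt\,ds+t^2g_s$.

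**(F2)** [GH] The gradient of $\kappa$ is a nonzero constant times $\mathcal O_g$.

Since $L_{N-1}$ is a multiple of $\delta d$, its kernel is always $\ker d$. We therefore study $L_{p-1}$ with
$$1\le p\le N-1,\qquad m=N-p\ge1 .$$

Define $W=W(s)$ on forms by $\langle W\alpha,\beta\rangle_g\,dv_g=\langle\alpha,\beta\rangle_{g_s}dv_{g_s}$. For a $p$-form $F$ and a polynomial $a(s)$ with $(p-1)$-form coefficients, set
$$\mathcal I(F,a)=[s^m]\int\Big(\langle W(F+da),F+da\rangle-s\langle Wa',a'\rangle\Big)dv_g,$$
$$\mathcal J(F,a)=\delta W(F+da)+s(Wa')'-mWa'.$$
The derivative of $\mathcal I$ with respect to $a$, in the direction $b$, is $2[s^m]\int\langle\mathcal J,b\rangle$.

The coefficient $[s^j]\mathcal J$ is $(j+1)(j-m)a_{j+1}$ plus terms in $F,a_0,\dots,a_j$. So there is a unique $a_F=\sum_{j=1}^m a_js^j$ with $\mathcal J(F,a_F)=O(s^m)$. Define a symmetric bilinear form by
$$\mathcal E_g(F,F)=\mathcal I(F,a_F).$$

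The next lemma is a radial-gauge version of the description of $L_k$ due to Aubry and Guillarmou [AG]. Write $\doteq$ for equality up to a nonzero constant depending only on $n$ and $p$.

**Lemma 2.1.** *For closed $F$, $\mathcal E_g(F,dv)\doteq\int\langle G_pF,v\rangle$. In particular, $\mathcal E_g(du,dv)\doteq\int\langle L_{p-1}u,v\rangle$.*

*Proof.* The variation formula gives $\mathcal E_g(F,dv)=\int\langle[s^m]\mathcal J(F,a_F),v\rangle$. Closed forms are locally exact, and $G_pd\doteq L_{p-1}$ by [BG, Theorem 2.4]. It therefore suffices to show $[s^m]\mathcal J(du,a_{du})\doteq L_{p-1}u$.

Mark ambient operators with tildes, and let $X=t\partial_t$, so that $|X|^2=4st^2$. Consider a $j$-form $t^w(\alpha+ds\wedge\gamma)$, where $\alpha,\gamma$ are $s$-dependent forms on $M$. By the coordinate formula for the divergence, the part of its codifferential free of $ds$ and $dt$ is
$$t^{w-2}W^{-1}\big\{\delta W\alpha+s(W\gamma)'-(N-j+w/2)W\gamma\big\}.\tag{2}$$

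Put $U=u+a_{du}$ and $J=\tilde\delta\tilde dU$. Then $\iota(X)J=0$, so $J=t^{-2}(J_0+ds\wedge J_1)$. By (2), $WJ_0=\mathcal J=O(s^m)$. Applying (2) to $\tilde\delta J=0$ gives $s(WJ_1)'-mWJ_1=O(s^m)$, so $J_1=O(s^m)$. Thus $J=|X|^{2m}R$ with $R$ smooth.

By [BG, §4], $L_{p-1}$ is, up to a constant, the self-adjoint part of the operator sending $u$ to the pullback of $\iota(X)\tilde\Delta^{m+2}\varepsilon(X)U$ to $\{s=0\}$. After pullback, the commutator tables of [BG] give
$$\iota(X)\tilde\Delta^{m+2}\varepsilon(X)U\doteq\iota(X)\tilde d\,\tilde\Delta^mJ=\mathcal L_X\tilde\Delta^mJ\doteq\tilde\Delta^mJ=\Big(\prod_{j=1}^m4j(m+1-j)\Big)R.$$
The last step uses the formula for $[\tilde\Delta^j,|X|^2]$ in the proof of [BG, Proposition 3.2]. The pullback of $R$ is a nonzero multiple of $[s^m]\mathcal J$, which is already self-adjoint as an operator on $u$. ∎

The construction has the following homogeneity property.

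**(H)** In coordinates, the integrand of $\mathcal E_g(F,F')$ is a universal sum of terms
$$c(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_r}g\;\partial^\beta F\,\partial^\gamma F',$$
with $c$ analytic and exactly $2m$ derivatives in total.

For a flat metric the recursion gives $\mathcal E(F,F)=(m!)^{-2}\int\langle(d\delta)^mF,F\rangle$, and this is the leading part in general.

Let $\mathcal X$ be the closure of the exact $p$-forms in the Sobolev space $L^2_m$. On $\mathcal X$, the form $\mathcal E_g$ is coercive plus compact. It depends smoothly on $g\in C^r$ for large $r$. Its negative index is finite, and by elliptic regularity its null space is the finite-dimensional space
$$K_g=d(\ker L_{p-1})\subset\mathcal H^p_g.$$

We write $\mathcal E_{g+\epsilon h}=\mathcal E^0+\epsilon\mathcal E^1_h+\epsilon^2\mathcal E^2_h+\cdots$ and
$$\mathcal S_h(F;G)=\mathcal E^2_h(F,F)+2\mathcal E^1_h(F,G)+\mathcal E^0(G,G).$$

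## 3. The response to a plane wave

A *polarisation* on Euclidean space is a unit covector $\xi$ together with a trace-free symmetric endomorphism $H$ such that $H\xi=0$. Endomorphisms act on forms as derivations. Write $F=\xi\wedge F_1+F_2$ with $\iota_\xi F_i=0$. Define quadratic forms
$$b_H(G)=|HG|^2-\frac{p}{2(2p+1)}|H|^2|G|^2,\qquad q_{\xi,H}(F)=b_H(F_2)-\frac Np\,b_H(F_1).\tag{3}$$
We also write $q_{\xi,H}(F,F')$ for the associated bilinear form.

**Lemma 3.1.** *Work on the flat torus $\mathbb R^n/2\pi\mathbb Z^n$, with integrals replaced by averages. Let $z$ be a coordinate, $\xi=dz$, $H$ diagonal, and $F$ constant. Put*
$$h=H\cos z,\qquad G=\tfrac Np\,d(\sin z\;HF_1).$$
*Then $\mathcal E^1_h(F,\cdot)+\mathcal E^0(G,\cdot)$ vanishes on exact forms, and*
$$\mathcal S_h(F;G)=\tfrac14c_m\,q_{\xi,H}(F),$$
*where $c_m>0$ depends only on $n$ and $m$.*

*Proof.* By (H), $\mathcal E^1_{h'}(F,F)=0$ for every $h'$, because its integrand is a total derivative. We may therefore use the path $g^\epsilon=\exp(\epsilon h)$.

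*The metric expansion.* By symmetry, $g^\epsilon_s=\exp S$, where $S=\epsilon S_1+\epsilon^2S_2+\cdots$ is diagonal and depends only on $s$ and $z$. At first order, (1) gives $S_1=f(s)H\cos z$, where
$$sf''-(N-1)f'+f=O(s^{N-1}).$$
Thus $f_0=1$ and $f_{j+1}=f_j/((j+1)(N-1-j))>0$ for $j\le N-2$. Put $c_j=[s^j]f^2$, which is positive for $j<N$.

With $y=f^2$ and $e=sf'^2$, we have, modulo $s^{N-1}$,
$$sy''-(N-1)y'+2y=2e,\qquad se'-(2N-1)e=-sy'.$$
Taking coefficients of $s^{m-1}$ and eliminating $e$ yields
$$mp(N+p)\,c_m=2(2p+1)\,c_{m-1}.\tag{4}$$

Let $\Pi$ be the projection onto $dz$. Since $S_1$ is transverse and trace-free, the $\epsilon^2$ term of twice the Ricci endomorphism is $-\frac12|\partial_zS_1|^2\Pi$ plus a $z$-derivative. Let $T$ be the $z$-average of $[s^m]S_2$. Averaging (1) gives
$$pT+\tfrac12(\operatorname{tr}T)I=-\theta\,\Pi,\qquad\theta=\frac{c_{m-1}|H|^2}{4m}.$$
Hence $\operatorname{tr}T=-\theta/(N+p)$. Using (4), we obtain
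$$\big\langle(\tfrac12\operatorname{tr}T-T)F,F\big\rangle=-\frac{c_m}4\,\frac{p|H|^2}{2(2p+1)}\Big(|F_2|^2-\frac Np|F_1|^2\Big).\tag{5}$$

*The corrector.* We have $W=\exp(\frac12\operatorname{tr}S-S)$. For $a=\epsilon\varphi(s)\sin z\,HF_1$,
$$\mathcal J(F,a)=\epsilon\,(s\varphi''-m\varphi'+\varphi-f)\sin z\,HF_1+O(\epsilon^2).$$
The recursion for $f$ shows that the bracket is $O(s^{m+1})$ when
$$\varphi=\frac1p\sum_{j=0}^m(N-j)f_js^j.$$
Since $\varphi(0)=N/p$, this proves the first assertion.

*The energy.* As $a=0$ is critical at $\epsilon=0$, changes of order $\epsilon^2$ in $a$ do not affect the $\epsilon^2$ coefficient of $\mathcal I$. So $\mathcal S_h(F;G)$ is the sum of (5) and
$$\tfrac14c_m|HF|^2+\tfrac12[s^m](\varphi^2-s\varphi'^2-2f\varphi)\,|HF_1|^2.$$
By the equation for $\varphi$,
$$[s^m](\varphi^2-s\varphi'^2-2f\varphi)=-[s^m]f\varphi=-\frac{N+p}{2p}c_m.$$
Adding the terms gives $\frac14c_mq_{\xi,H}(F)$. ∎

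**Lemma 3.2.** *If $F\ne0$, then $q_{\xi,H}(F)\ne0$ for some polarisation. If $p=1$ and $F,F'\neq0$, then $q_{\xi,H}(F,F')>0$ for some polarisation.*

*Proof.* We use only $H$ with eigenvalues $1,-1,0,\dots,0$.

*Case $p=1$.* Normalise $F,F'$ to unit length and put $c=\langle F,F'\rangle$. In a plane containing both, let $\xi$ bisect their angle. Take $H$ supported in an orthogonal plane. Then
$$q_{\xi,H}(F,F')=\tfrac16\big((N+1)+(N-1)c\big)>0.$$

*Case $p=2$.* Here $n\ge6$. Write $F=\sum\lambda_ie^{2i-1}\wedge e^{2i}$ with $\lambda_1\ne0$, and take $\xi=e^n$. Both $\operatorname{diag}(1,-1,0,\dots)$ and $\operatorname{diag}(1,0,-1,0,\dots)$ annihilate $F_1$. Only the first annihilates $F_2$. So the two values of $q(F)$ differ.

*Case $p\ge3$.* Suppose $q_{\xi,H}(F)=0$ for all polarisations. Averaging over signed permutations of the coordinates shows that $q_{\xi,H}$ has trace zero on $\Lambda^p$. With $\nu=p/(2p+1)$, this trace is
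$$2\tbinom{n-3}{p-1}-\nu\tbinom{n-1}{p}-\tfrac Np\Big[2\tbinom{n-3}{p-2}-\nu\tbinom{n-1}{p-1}\Big]
=m\tbinom{n-1}{p-1}\Big[\frac{2(p+1)(n-p)}{p(n-1)(n-2)}-\frac1{2p+1}\Big].$$
It vanishes only if $p(2m^2-9m-6p)=2m$. In that case $j=2m/p$ is a positive integer and
$$jp(jp-9)=12p+2j.$$
This forces $jp>9$ and $p\mid2j$, so $p(jp-9)=12p/j+2\le26$.

For $p=3$ these conditions give $j\ge6$. For $p=4$ they give $j\ge4$. For $p\ge5$ they give $jp\ge18$. In each case $p(jp-9)\ge27$, a contradiction. ∎

## 4. The generic Hodge theorem

Fix $g$, and write $\mathcal X=K_g\oplus\mathcal X'$ with $\mathcal X'$ closed. For $g'$ near $g$, the form $\mathcal E_{g'}$ is invertible on $\mathcal X'$. For $F\in\mathcal H^p_g$, let $F_{g'}$ be the unique element of $F+\mathcal X'$ that is $\mathcal E_{g'}$-orthogonal to $\mathcal X'$. Put
$$\Phi_{g'}(F,F')=\mathcal E_{g'}(F_{g'},F'_{g'}).$$
Then
$$K_{g'}=\{F_{g'}:F\in K_g,\ \Phi_{g'}(F,K_g)=0\}.\tag{6}$$

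Expand $\Phi_{g+\epsilon h}=\Phi_g+\epsilon\Phi^1_h+\epsilon^2\Phi^2_h+\cdots$. The form $\Phi^1_h$ is the restriction of $\mathcal E_h^1$. The number $\Phi^2_h(F,F)$ is the critical value of $\mathcal S_h(F;\cdot)$ on $\mathcal X'$.

**Lemma 4.1.** *Let $(\xi_i,H_i)$ be polarisations at finitely many distinct points $y_i$. There are smooth tensors $h_{i,\lambda}$, each of whose $C^r$ norms grows at most polynomially as $\lambda\to\infty$, such that $\Phi^1_{h_{i,\lambda}}=O(\lambda^{-\infty})$ and*
$$\Phi^2_{\sum x_ih_{i,\lambda}}(F,F')\longrightarrow\sum_i x_i^2\,q_{\xi_i,H_i}\big(F(y_i),F'(y_i)\big)$$
*for all real $x_i$ and all $F,F'\in\mathcal H^p_g$.*

*Proof.* It suffices to take $F=F'$. First consider one point. Choose coordinates $y$ centred there, with $g(0)=I$, $\xi=dz$ and $H$ diagonal. Take $\chi\in C_c^\infty(\mathbb R^n)$ with $\int\chi^2=4/c_m$, and put $\chi_\lambda=\lambda^{n/4}\chi(\lambda^{1/2}y)$. Define
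$$h=\lambda^{-m}\chi_\lambda H\cos\lambda z,\qquad G=\tfrac Np\,d\big(\lambda^{-m-1}\chi_\lambda\sin\lambda z\;HF_1(0)\big).$$

Call $A_\lambda e^{\pm i\lambda z}$ a *packet of order $e$* if $A_\lambda$ is supported in $|y|\le C\lambda^{-1/2}$ and
$$|\partial^\alpha A_\lambda|\le C_\alpha\lambda^{e+n/4+|\alpha|/2}.$$
Such a packet has $L^2_j$ norm $O(\lambda^{e+j})$ for every $j\in\mathbb Z$. For negative $j$, this follows by repeated integration by parts in $z$.

A derivative raises the order by $1$ if it falls on the exponential, and by $\frac12$ otherwise. Multiplication by a smooth function vanishing at $0$ lowers the order by $\frac12$. Both $h$ and $G$ have order $-m$.

Each entry of $\Phi_h^1$ is the integral of $h$ against a fixed smooth tensor, so it is $O(\lambda^{-\infty})$.

Consider the residual $\mathcal E^1_h(F,\cdot)+\mathcal E^0(G,\cdot)$, and move all derivatives off the test form. By (H), freezing $g$ and $F$ at $0$ and discarding derivatives of $\chi_\lambda$ changes it by $O(\lambda^{-1/2})$ in $L^2_{-m}$. What remains is the Euclidean pairing with
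$$\lambda^m\chi_\lambda\cos(\lambda z)\,\Theta,$$
where $\cos z\,\Theta$ is the residual on the torus.

Lemma 3.1 says that $\iota_{\xi}\Theta=0$. So, up to another $O(\lambda^{-1/2})$ error, this form is the Euclidean codifferential of $-\lambda^{m-1}\chi_\lambda\sin(\lambda z)\,dz\wedge\Theta$. That codifferential annihilates closed forms. Hence the residual tends to zero in $\mathcal X^*$.

Also $G\rightharpoonup0$ in $\mathcal X$, so its $K_g$-component tends to zero. Since $\mathcal E^0$ is invertible on $\mathcal X'$, it follows that
$$\Phi^2_h(F,F)=\mathcal S_h(F;G)+o(1).$$
The same freezing shows that $\mathcal S_h(F;G)$ is, up to $o(1)$, the integral of $\chi_\lambda^2$ times the torus integrand evaluated at $\lambda z$. By Lemma 3.1, this tends to $q_{\xi,H}(F(0))$.

For several points, add the tensors and correctors with weights $x_i$. Their supports are disjoint for large $\lambda$, so the residuals and the values of $\mathcal S$ add. ∎

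**Proof of Theorem B(1).** By (6), $\dim K_g$ is upper semicontinuous, so $\{K_g=0\}$ is open.

In any nonempty open set of metrics, choose $g$ minimising $\dim K_g$. By (6), $\Phi_{g'}$ vanishes on $K_g\times K_g$ for all nearby $g'$. Lemma 4.1 then gives $q_{\xi,H}(F(y))=0$ for every $F\in K_g$, every point $y$ and every polarisation. By Lemma 3.2, $K_g=0$.

Intersect these open dense sets over $p$. The statement about representatives follows from [BG, Theorem 2.6]. ∎

**Proof of Theorem B(2).** The index of $\mathcal E_g$ is finite, and is locally constant where $K_g=0$. It suffices to show that it is unbounded.

In Lemma 3.1 take
$$H=\operatorname{diag}(1,-1,0,\dots),\qquad z=y^3,\qquad F=dy^4\wedge\cdots\wedge dy^{p+3}.$$
Then $G=0$ and $q(F)<0$. So $F$ has negative mean energy for the periodic metric $g^\epsilon$ on $\mathbb R^n$, for some small fixed $\epsilon$.

This metric is independent of $y^4$. Hence the mean energy of $\cos(\omega y^4)F$ tends to half that of $F$ as $\omega\to0$. Fix a small $\omega>0$. This form has a periodic primitive. Cutting off the primitive near the boundary of a cube of side $R$ gives a compactly supported exact form of energy $-cR^n+O(R^{n-1})$, with $c>0$.

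Fix a large $R$. We may place any number of disjoint copies of this Riemannian cube in $M$ and extend the metric. Thus the index is unbounded. ∎

**Corollary 4.2.** *Every $M$ has a metric $g$ and a function $u\in\ker P_g$ with $du\ne0$ on a dense set.*

*Proof.* Take $p=1$. Real-analytic metrics are dense, so two of them have $K=0$ and different indices. The segment joining them contains an analytic metric with a nonconstant $u\in\ker P$. By ellipticity, $u$ is analytic. ∎

## 5. Persistence of null functions

From now on $p=1$. Call $(g,u)$ *stable* if $u\in\ker P_g$ is nonconstant and $h\mapsto\mathcal E^1_h(du,\cdot)$ maps onto $K_g^*$.

**Lemma 5.1.** *Suppose $P_gu=0$ and $du\ne0$ on a dense set. Put $\Psi(g')=\Phi_{g'}(du,\cdot)\in(\mathcal H^1_g)^*$. Then $\Psi$ has zeros arbitrarily near $g$ at which it is a submersion. Moreover, $(g,u)$ is a $C^\infty$ limit of stable pairs.*

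*Proof.* Consider the functionals $F\mapsto q_{\xi,H}(du(y),F(y))$ on $\mathcal H_g^1$. By Lemma 3.2, every nonzero $F$ makes one of them positive. By separation of convex sets, finitely many of them, say $w_1,\dots,w_r$, contain $0$ in the interior of their convex hull. After a small perturbation, their base points are distinct.

Therefore $x\mapsto\sum x_i^2w_i$ has a zero with all $x_i\neq0$, and it is a submersion there.

Take the tensors of Lemma 4.1. Adding $O(\lambda^{-\infty})$ corrections from a fixed finite-dimensional space, arrange that $D\Psi_g(h_{i,\lambda})=0$. The polynomial bounds ensure that the limit in that lemma is unchanged.

Fix a large $\lambda$. As $\epsilon\to0$, the maps
$$x\longmapsto\epsilon^{-2}\Psi\Big(g+\epsilon\sum x_ih_{i,\lambda}\Big)$$
converge locally in $C^1$ to a quadratic map close to $\sum x_i^2w_i$. The implicit function theorem gives the required zeros $g'$.

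By (6), $du'=(du)_{g'}$ lies in $K_{g'}$. For $0\ne F_{g'}\in K_{g'}$, orthogonality to $\mathcal X'$ gives
$$D\Psi_{g'}(h)(F)=\partial_\epsilon\big|_{0}\,\mathcal E_{g'+\epsilon h}(du',F_{g'}).$$
This is nonzero for some $h$, so $(g',u')$ is stable. After normalising the additive constant, elliptic estimates give $u'\to u$ smoothly as $g'\to g$. ∎

**Proof of Theorem B(3).** Take $(g,u)$ from Corollary 4.2. If the given class has no representative in $\mathcal H^1_g$, we are done. Otherwise, let $\theta\in\mathcal H^1_g\setminus K_g$ represent it.

By Lemma 5.1, some value $\Psi(g'')$ vanishes on $K_g$ but not on $\theta$. Then $(du)_{g''}\in K_{g''}$, and for every function $f$,
$$\mathcal E_{g''}\big((du)_{g''},\theta+df\big)=\Psi(g'')(\theta)\neq0.$$
By Lemma 2.1, no form $\theta+df$ is conformally harmonic for $g''$. ∎

The next proposition transfers null functions from the sphere to other manifolds.

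**Proposition 5.2.** *On $S^n$, suppose $P_gu=0$ and $du\ne0$ on a dense set. Let $x_1,\dots,x_l$ be distinct points of $S^n$. Let $(M_i,\gamma_i)$ be closed connected Riemannian $n$-manifolds, and put $\mu_i=\kappa(\gamma_i)-\Lambda_n$. Then $M_1\#\cdots\#M_l$ carries metrics $g_j$ and functions $u_j\in\ker P_{g_j}$ such that*
$$\kappa(g_j)\to\kappa(g)+\sum\mu_i,\qquad\int u_jQ_{g_j}\to\int uQ_g+\sum\mu_iu(x_i),$$
$$\min u_j\to\min u,\qquad\max u_j\to\max u.$$

*Proof.* By Lemma 5.1, Theorem B(1) and a diagonal argument, we may assume that $(g,u)$ is stable and $\ker P_{\gamma_i}=\mathbb R$.

We use the following form of the implicit function theorem. A zero of a Banach space map at which the derivative is right-invertible persists, with the same property, under $C^1$-small perturbations.

**Step 1: flattening.** Put $\tau=n/(n-1)$. Functions in the Sobolev space $L^\tau_n$ are continuous, and their $j$-th derivatives lie in $L^{n\tau/j}$. Every term of $Q_gdv_g$, and of
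$$\mathcal P(g,w)=P_gw\,dv_g,$$
contains exactly $n$ derivatives. By Hölder's inequality, these are smooth maps from $L^\tau_n$ data to $L^\tau$. The map $\mathcal P$ takes values in the densities of integral zero.

Any metric is an $L^\tau_n$ limit of smooth metrics that are flat near a given point. Indeed, cutting off $g-I=O(|y|^2)$ at radius $r$ in normal coordinates makes a change of norm $O(r^{2-n+n/\tau})=O(r)$. Invertibility of $P$ modulo constants is an open condition in this topology. So we may assume that each $\gamma_i$ is flat near a point.

By stability, there are finitely many smooth tensors $h_\alpha$ such that
$$(a,w)\longmapsto\mathcal P(g_a,w),\qquad g_a=g+\sum a_\alpha h_\alpha,\tag{7}$$
has right-invertible derivative at $(0,u)$. Since $\mathcal E^1_h(du,dv)$ integrates $h$ against a smooth tensor, we may take the $h_\alpha$ to vanish near the $x_i$.

Flatten $g$ near the $x_i$ and apply persistence to (7). After a constant rescaling, we may assume that the $x_i$ are centres of disjoint flat unit balls on which the $h_\alpha$ vanish.

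**Step 2: gluing.** We describe the construction at one point. It is carried out in each ball, and the error terms add.

Let $\mathcal W\subset L^\tau_n$ consist of the functions with $\Delta^Nw=0$ on $B_{1/2}$. Let $\mathcal Y$ consist of the $L^\tau$ densities of integral zero that vanish on $B_{1/2}$. Restricted to $w\in\mathcal W$, the map (7) still has right-invertible derivative, now with target $\mathcal Y$.

Inversion at a flat point $x'\in M_i$ gives a conformal metric $\hat\gamma$ on
$$M_i\setminus\{x'\}=M^0\cup\{Y\in\mathbb R^n:|Y|\ge1\}.$$
Here $M^0$ is compact, and $\hat\gamma$ is Euclidean on a neighbourhood of the second piece. The difference $\int Q_{\hat\gamma}-\kappa(\gamma_i)$ is a universal flux through a small sphere about $x'$. Evaluating it on the conformal round sphere gives $\int Q_{\hat\gamma}=\mu_i$.

Replace $B_\epsilon\subset (S^n,g_a)$ by $(M^0,\epsilon^2\hat\gamma)$, using $y=\epsilon Y$. Choose a cutoff $\zeta$ that vanishes near $M^0$ and equals $1$ for $|Y|\ge2$. For $w\in\mathcal W$, define a function on the glued manifold by
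$$\tilde w=w(0)+\zeta\,(w-w(0)).$$

On the region inside $|y|=1/2$, the density $f=P\tilde w\,dv$ is supported in $1\le|Y|\le2$. By interior estimates, it is $O(\epsilon\|w\|)$ in every $C^r$ norm in the variable $Y$. It has integral zero, because it is $\Delta^N$ of the compactly supported Euclidean function $(\zeta-1)(w(\epsilon Y)-w(0))$.

Solve
$$P_{\gamma_i}\phi\,dv_{\gamma_i}=-f,\qquad\phi(x')=0$$
on $M_i$. Then $\phi=O(\epsilon\|w\|)$ in every $C^r(M_i)$. On the Euclidean end, this gives
$$|\partial_Y^\alpha\phi|\le C_\alpha\,\epsilon\|w\|\,|Y|^{-1-|\alpha|}.$$

Let $\eta$ be a fixed cutoff equal to $1$ inside $|y|=3/4$ and to $0$ outside $B_1$. Put $E_\epsilon w=\tilde w+\eta\phi$. By conformal invariance, $P(E_\epsilon w)\,dv$ vanishes inside $|y|=1/2$. Elsewhere it equals
$$\mathcal P(g_a,w)+R_\epsilon w,$$
where $R_\epsilon$ is linear, supported in $B_1\setminus B_{3/4}$, and of norm $O(\epsilon^2)$. Integrating over the glued manifold shows that $R_\epsilon w\in\mathcal Y$.

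By persistence, this expression has zeros $(a_\epsilon,w_\epsilon)\to(0,u)$. The functions $E_\epsilon w_\epsilon$ lie in $\ker P$, so they are smooth. They differ uniformly by $o(1)$ from $u$ on $S^n\setminus B_\epsilon$, and from $u(x_i)$ on $M^0$. The Q-density vanishes on the neck and equals $Q_{\hat\gamma}dv_{\hat\gamma}$ on $M^0$. All four limits follow. ∎

## 6. Total Q-curvature in dimensions at least six

**Proposition 6.1.** *If $n\ge6$, then $\kappa$ takes every real value on the metrics of $M$.*

*Proof.* Let $Y$ and $\Sigma$ be closed orientable hyperbolic manifolds of dimensions $3$ and $2$. Put $Z=Y\times\Sigma^{N-2}$, with the factors scaled so that $\operatorname{Ric}_Z=-(n-2)g_Z$.

For $g=dt^2+g_Z$ on $(\mathbb R/2\pi\mathbb Z)\times Z$, substitution shows that
$$g_s=(1+s)^2dt^2+(1-s)^2g_Z$$
makes the left side of (1) vanish identically. This is one of the Gover–Leitner product solutions. So $\mathcal O_g=0$, and $g$ is critical for $\kappa$. Since $\kappa$ is proportional to the length of the circle, $\kappa(g)=0$.

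Let $B\neq0$ be a trace-free, divergence-free symmetric endomorphism on one factor $\Sigma$. The real part of a holomorphic quadratic differential provides one. It does not change the Gauss curvature to first order.

Under the variation $g_s(I+\epsilon\phi(s,t)B)$, the variation of $A$ is $\phi'B$. The variation of the Ricci endomorphism is $-\frac12(1+s)^{-2}\phi_{tt}B$; its mixed components vanish by the Codazzi equation. So the linearisation of the left side of (1) is
$$\Big(s\phi''+\tfrac12s(\operatorname{tr}A)\phi'-(N-1)\phi'-(1+s)^{-2}\phi_{tt}\Big)B.$$
The bracket is exactly $W^{-1}\mathcal J(0,\phi)$ for $p=1$. By (F1) and Lemma 2.1, the variation of $\mathcal O$ in the direction $\cos(\omega t)B$ is therefore a fixed nonzero multiple of $(P_g\cos\omega t)B$.

This scalar equation is unchanged if $Z$ is replaced by hyperbolic $(n-1)$-space. In that case, locally,
$$g=r^{-2}(r^2dt^2+dr^2+dx^2),\qquad P_g=r^n\Delta^N_{\mathrm{flat}}.$$
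Hence
$$P_g\cos\omega t=\pi(\omega)\cos\omega t,\qquad\pi(\omega)=\prod_{j=0}^{N-1}(\omega^2-4j^2).$$
By (F2), there is a constant $c\ne0$, independent of $\omega$, such that
$$\kappa\big(g(I+\epsilon\cos(\omega t)B)\big)=c\,\epsilon^2\pi(\omega)\int\cos^2(\omega t)|B|^2+O(\epsilon^3).$$
Since $\pi(1)\pi(3)<0$, the functional $\kappa$ takes both signs on $S^1\times Z$.

By Hirsch's theorem, $Y$ embeds in $\mathbb R^5$. Its normal bundle is an oriented plane bundle with zero Euler class, so it is trivial. Also $\Sigma\times\mathbb R$ embeds in $\mathbb R^3$. Iterating gives open embeddings
$$Z\times\mathbb R\subset Y\times\mathbb R^{n-3}\subset\mathbb R^n\subset M.$$

Lift a metric on $S^1\times Z$ with total Q-curvature $\kappa_1\ne0$ to $\mathbb R\times Z$. Place a neighbourhood of one period in $M$, and extend the metric. Inserting $j$ further periods preserves the diffeomorphism type and adds $j\kappa_1$ to $\kappa$.

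Thus $\kappa$ is unbounded in both directions. The space of metrics is connected, so every value occurs. ∎

## 7. An example on the four-sphere

In dimension four, the Chern–Gauss–Bonnet formula bounds $\kappa$ above. We use a direct construction instead.

**Proposition 7.1.** *There are metrics $g$ on $S^4$, with $\kappa(g)$ arbitrarily negative, and functions $u\in\ker P_g$ such that*
$$\min u=0,\qquad\int uQ_g\,dv_g>0,$$
*and $du\ne0$ on a dense set.*

*Proof.* Here
$$P=\Delta^2+\delta(\tfrac23R-2\operatorname{Ric})d,\qquad Q=\tfrac16(\Delta R+R^2-3|\operatorname{Ric}|^2).$$
Primes now denote $d/dt$. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant orthonormal coframe on the unit sphere $S^3$. Consider
$$dt^2+e^{-2\beta(t)}(\sigma_1^2+\sigma_2^2)+e^{4\beta(t)}\sigma_3^2.$$
Its volume form is independent of $\beta$. Its Ricci eigenvalues are
$$-6\beta'^2\ \ (\text{along }\partial_t),\qquad 4e^{2\beta}-2e^{8\beta}+\beta''\ \ (\text{twice}),\qquad 2e^{8\beta}-2\beta''.$$
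Put $U(\beta)=(4e^{2\beta}-e^{8\beta})/3$. For functions of $t$, we obtain
$$Pu=u''''-(Vu')',\qquad V=4U+8\beta'^2,\tag{8}$$
$$Q=-(U-\beta'^2)''-12U\beta'^2-12\beta'^4-3\big(\beta''+\tfrac12U_\beta\big)^2.\tag{9}$$

**Step 1: a profile on the half-line.** Choose $0\le\chi\le1$, with $\chi=1$ for $t\le\frac12$ and $\chi=0$ for $t\ge1$. For $c\in[\frac34,1]$ and $t>0$, set
$$\beta=\tfrac14\chi(t)\log(c/t).$$
For $t\ge\frac12$ we have $e^{6\beta}\le2^{3/2}<4$, so $V>0$. For $t\ge1$ we have $V=4$ and $Q=0$. For $t\le\frac12$,
$$t^2V+\tfrac14=\tfrac34-\tfrac43c^2+\tfrac{16}3c^{1/2}t^{3/2},\tag{10}$$
$$t^4Q=\tfrac94c^2+\tfrac{21}{64}-3\big(\tfrac14-\tfrac43c^2\big)^2+O(t^{3/2}).\tag{11}$$
At $c=\frac34$, the constant term is $0$ in (10) and $\frac{27}{32}$ in (11). So there is $t_0\in(0,\frac12)$ such that, for $t\le t_0$ and $c$ near $\frac34$,
$$Q\ge\tfrac12t^{-4},\qquad|t^2V+\tfrac14|\le\tfrac14.\tag{12}$$

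Let $v_c$ solve $v''=Vv$, with $v_c=e^{-2t}$ for $t\ge1$. Then $v_c>0$ and $v_c'<0$ on $[\frac12,\infty)$. The function $y=t^{-1/2}v_c$ satisfies
$$(t\partial_t)^2y=(t^2V+\tfrac14)y.$$
This has three consequences.

- For $c=\frac34$, the coefficient is positive. Convexity in $\log t$ gives $v_{3/4}\ge c_0\sqrt t$ on $(0,\frac12]$, with $c_0>0$.
- For $c>\frac34$, the coefficient has a negative limit as $t\to0$. By Sturm comparison, $v_c$ has a largest zero $t_c>0$. Continuous dependence gives $t_c\to0$ as $c\downarrow\frac34$.
- By (12) and Gronwall's inequality applied to $\frac12|y|+|t\partial_ty|$, we have $|y|\le Ct^{-1/2}$. So $v_c$ is uniformly bounded for $c$ near $\frac34$.

Put $u_c(t)=\int_{t_c}^tv_c$ for $t\ge t_c$. These functions are nonnegative and uniformly bounded. Fix a function $w(t)$ equal to $0$ for $t\le1$ and to $-t$ for $t\ge2$. Then $Q+Pw$ vanishes for $t\ge2$, and
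$$I_c:=\int_{t_c}^\infty u_c\,(Q+Pw)\,dt\ \ge\ \tfrac12\int_{t_c}^{t_0}u_c\,t^{-4}dt-C.$$
For $0<t\le t_0$, we have $\liminf_{c\downarrow3/4}u_c(t)\ge\frac23c_0t^{3/2}$. Fatou's lemma therefore gives $I_c\to+\infty$. Fix $c>\frac34$ with $I_c>0$.

**Step 2: reflection.** Choose a smooth even function $\psi\ge0$ with $\psi(x)=|x|$ for $|x|\ge1$. For $a$ near $t_c$ and small $\epsilon>0$, define a profile on $\mathbb R$ by
$$\tilde\beta(t)=\beta\Big(a+\epsilon\psi\big((t-a)/\epsilon\big)\Big).$$
It is even about $a$ and equals $\beta$ for $t\ge a+\epsilon$. In the layer $|t-a|\le\epsilon$, we have $\tilde\beta^{(j)}=O(\epsilon^{1-j})$ for $j\ge1$. Hence $\tilde V=O(1)$ and $\tilde Q=O(\epsilon^{-2})$ there.

Let $v$ solve $v''=\tilde Vv$ and equal $v_c$ for $t\ge a+\epsilon$. Then $v-v_c=O(\epsilon)$ in $C^1[a,a+\epsilon]$. Since $v_c(t_c)=0<v_c'(t_c)$, the intermediate value theorem gives $a=t_c+O(\epsilon)$ for which $v(a)=0$. Then $v$ is odd about $a$ and positive on $(a,\infty)$.

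Put $u=\int_a^tv$. This function is even about $a$ and nonnegative, and $Pu=0$ by (8).

Extend $w|_{[a,\infty)}$ evenly about $a$, and multiply the metric by $e^{2w}$. Each end becomes a punctured Euclidean ball. On the right end, the radius is $r=e^{-t}$ and $u=\text{const}-r^2/2$; the left end is its mirror image. So the metric and $u$ extend smoothly to $S^4$. Call the resulting metric $g$. The differential $du$ vanishes only on the equator and at the poles.

In the layer, $u=O(\epsilon^2)$, so its contribution to $\int uQ_g$ is $O(\epsilon)$. Therefore
$$\int uQ_g\,dv_g\longrightarrow2|S^3|\,I_c>0.$$

Finally, integrate (9). The first term integrates to zero. The second and third terms, and the terms from $w$, contribute $O(1)$. The integral of $\tilde\beta''$ across the layer tends to $2\beta'(t_c)\ne0$. By Cauchy–Schwarz, the last term contributes at most $-c_1/\epsilon$, with $c_1>0$. So $\kappa(g)\to-\infty$. ∎

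## 8. Proofs of Theorems A and C

**Proof of Theorem A for $n=4$.** Choose any metric $\gamma$ on $M$, and put $\mu=\kappa(\gamma)-\Lambda_4$. Take $(g,u)$ from Proposition 7.1 with $\kappa(g)+\mu<0$. Apply Proposition 5.2 at a point where $u=0$.

For large $j$, the function $v_j=u_j-\min u_j\ge0$ lies in $\ker P_{g_j}$ and satisfies
$$\int_M v_jQ_{g_j}\,dv_{g_j}>0,\qquad\int_M Q_{g_j}\,dv_{g_j}<0.$$
Both integrals are conformally invariant. The first forces the Q-curvature of every metric in $[g_j]$ to be positive somewhere. The second forces it to be negative somewhere. ∎

**Proof of Theorem A for $n\ge6$.** Take $(g,u)$ on $S^n$ from Corollary 4.2, and choose points with $u(x_1)\ne u(x_2)$. Solve the linear system
$$\kappa(g)+\mu_1+\mu_2=0,\qquad\int uQ_g+\mu_1u(x_1)+\mu_2u(x_2)=1.$$
By Proposition 6.1, there are metrics $\gamma_1$ on $M$ and $\gamma_2$ on $S^n$ with $\kappa(\gamma_i)=\Lambda_n+\mu_i$.

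Proposition 5.2 gives metrics $g_j$ on $M$ and uniformly bounded $u_j\in\ker P_{g_j}$, with $\kappa(g_j)\to0$ and $\int u_jQ_{g_j}\to1$. So for large $j$,
$$\Big|\int u_jQ_{g_j}\,dv_{g_j}\Big|>\|u_j\|_\infty\Big|\int Q_{g_j}\,dv_{g_j}\Big|.$$
Both sides are conformally invariant. The inequality is impossible for a metric with $Q\ge0$ everywhere or $Q\le0$ everywhere. ∎

In both cases $\kappa(g_j)<\Lambda_n$ for large $j$, so these examples violate only the kernel hypothesis of [DM, N].

**Proof of Theorem C.** The functional $\kappa$ is nonconstant on the metrics of $M$. This follows from Proposition 6.1 when $n\ge6$, and from Propositions 5.2 and 7.1 when $n=4$. It is real-analytic along line segments of metrics, so it is not constant on any open set.

Hence $\kappa\notin\{\Lambda_n,2\Lambda_n,\dots\}$ is an open dense condition. By Theorem B(1), so is $\ker P=\mathbb R$. Both conditions are conformally invariant, and the theorem of [DM, N] applies on their intersection. ∎
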